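\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\<{\langle}
\renewcommand\>{\rangle}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fa{\mathfrak{a}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Nonlinear Landau damping for the unscreened Vlasov-Poisson system in $1D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small, analytic, neutral perturbations of the Lorentzian equilibrium of the Vlasov-Poisson system on the real line are shown to be global and to Landau damp. The electric field approaches a linear plasma wave of size $1/t$, and the distribution function scatters along corrected trajectories.
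\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{Presentation of the equation}

The distribution $F(t,x,v)$ of collisionless electrons moving on a line, in a background of motionless ions, obeys in suitable units
\begin{equation}\label{VP}
\partial_tF+v\partial_xF+E\partial_vF=0,\qquad \partial_xE=\rho:=\int_\R F\,dv-1,\qquad E(t,\pm\infty)=0.
\end{equation}
We are interested in the Lorentzian (or Poisson) equilibrium
\begin{equation*}
\mu(v)=\frac{1}{\pi(1+v^2)}.
\end{equation*}
For the linearized equation, the plasma wave of frequency $\xi$ oscillates with period $2\pi$ and is damped at the rate $|\xi|$. The question is whether damping persists for the nonlinear equation on $\R\times\R$.

\medskip

There are reasons for doubt. Long waves are damped so weakly that the linear field has size $1/t$ even for neutral data, which is not integrable in time. A localized perturbation of size $\eps$ spreads into a beam of density $\eps/t$ and velocity spread $1/t$. The Debye length $(\eps t)^{-1/2}$ of this beam tends to zero, so one expects a loss of derivatives of two-stream type. Finally, the tail of $\mu$ contains electrons fast enough to resonate with any wave. Informally, these obstacles are met as follows.
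\begin{enumerate}
\item Germain, Masmoudi and Pausader \cite{GMP} faced a non-integrable linear wave in the $3D$ Euler-Poisson system with nonzero charge. They observed that its gradient is integrable, and that the wave oscillates out of resonance with the nonlinear terms. We apply their idea along each particle trajectory. Up to a total time derivative, the force is the gradient of a quantity of size about $1/t$.
\item We work in complex domains whose aperture shrinks like a small power of $t$. A trajectory leaves the boundary at a definite speed, which pays for the lost derivatives.
\item Fast electrons would graze a straight boundary for too long. We therefore bound the domains by hyperbolas, whose curvature limits the duration of the resonance.
\end{enumerate}

\subsection{Main result}

It is convenient to prescribe the data at $t=1$. Given $0<\lambda\le1/10$, let
\begin{equation*}
\Sigma=\{x\in\mathbb{C}:\ |\Im x|<2\lambda\<\Re x\>\}.
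\end{equation*}
For $F(1)=\mu+f_0$, we write $\rho_0=\int f_0\,dv$, $j_0=\int vf_0\,dv$, $E_0=\int_{-\infty}^x\rho_0$, and we define the linear plasma wave
\begin{equation*}
E^{osc}(t)=e^{-(t-1)|\partial_x|}\big[\cos(t-1)E_0+\sin(t-1)(|\partial_x|E_0-j_0)\big].
\end{equation*}

\begin{thm}\label{MainThm}
There is $\eps_0=\eps_0(\lambda)>0$ with the following property. Let $f_0$ be holomorphic on $\Sigma\times\Sigma$ and real on $\R^2$, and suppose that for some $\eps\le\eps_0$
\begin{equation}\label{Data}
|f_0(x,v)|\le\eps\<x\>^{-2}\<v\>^{-4}\ \text{ on }\Sigma\times\Sigma,\qquad\iint_{\R^2}f_0\,dxdv=0.
\end{equation}
Then \eqref{VP} has a global $C^1$ solution with $F(1)=\mu+f_0$. It is unique among $C^1$ solutions with $E\in L^\infty_{loc}([1,\infty);L^2\cap W^{1,\infty})$, and it satisfies
\begin{gather}
|E(t,x)|\lesssim\frac{\eps\log(2t)}{t^{1/3}(t+|x|)^{2/3}},\qquad\|\rho(t)\|_{L^\infty}\lesssim\eps t^{-2+1/100},\label{Decay}\\
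\|E(t)-E^{osc}(t)\|_{L^\infty}\lesssim\eps t^{-1-1/200}.\label{Asym}
\end{gather}
In addition, $F$ scatters along the corrected trajectories of Corollary \ref{Scat}.
\end{thm}

If $E_0\in L^1$, then \eqref{Asym} gives, uniformly in $v$ as $t\to\infty$,
\begin{equation*}
tE(t,tv)=\mu(v)\Big[\cos(t-1)\int E_0\,dx-\sin(t-1)\int j_0\,dx\Big]+o(1).
\end{equation*}
The field then decays exactly like $1/t$, unless both integrals vanish.

Nonlinear Landau damping on the torus is due to Mouhot and Villani \cite{MV}. On the whole space the Penrose condition degenerates at low frequency; for the linear theory see \cite{GS,BMM2,HNR2}. When the interaction is screened, nonlinear damping was proved in dimension $d\ge3$ in \cite{BMM,HNR}, and for $d=2$ by Huang, Nguyen and Xu \cite{HNX}, who note that their method fails for $d=1$. Wei \cite{Wei} treated the screened equation on the line near vacuum. For the Coulomb interaction, Ionescu, Pausader, Wang and Widmayer \cite{IPWW} proved the stability of the Poisson equilibrium for $d=3$, and a shorter proof is in \cite{NWZ}. The closest result is that of Ionescu and Nguyen \cite{IN}, on neutral perturbations for $d=2$. To our knowledge, Theorem \ref{MainThm} is the first such result in the remaining dimension $d=1$.

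Besides the idea from \cite{GMP}, which rests on the normal forms of Shatah \cite{Sha}, we use the Lagrangian approach of \cite{HNR,IPWW}. Subtracting the linear response and exploiting the equations for the first moments of what is left comes from \cite{NWZ}. Characteristics were parametrized by their two endpoints in \cite{HRV}, and shrinking domains of analyticity are a classical tool.

The proof uses the explicit form of $\mu$ and the analyticity of the data. It does not cover charged perturbations, whose field in $1D$ does not vanish at infinity.

\section{Notations}

\begin{itemize}
\item Implicit constants in $\lesssim$ and $\simeq$ depend only on $\lambda$ and on the indicated subscripts.
\item For $x\in\mathbb{C}$, we write $x_1=\Re x$ and $\<x\>=(1+|x|^2)^{1/2}$.
\item We fix $\delta=1/300$ and set, for $t\ge1$,
\begin{equation*}
r(t,x)=\sqrt{t^2+x_1^2},\qquad\Omega_t=\{x\in\mathbb{C}:\ |\Im x|<\lambda t^{-\delta}r(t,x)\}\subset\Sigma.
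\end{equation*}
The region above the lower boundary of $\Omega_t$ is called $\Omega_t^+$.
\item The Cauchy integral $\cC g(x)=\frac1{2\pi i}\int_\R\frac{g(y)}{y-x}dy$, $\Im x>0$, extends the projection of $g$ on positive frequencies. If $g$ is holomorphic and $O(\<x\>^{-2/3})$ in $\Omega_t$, lowering the contour continues $\cC g$ to $\Omega_t^+$.
\item We set $D=\partial_t-i\partial_x$. On frequencies $\xi>0$, it acts as $\partial_t+|\xi|$.
\end{itemize}

\section{Preliminary steps}

We first rewrite \eqref{VP} as a fixed point problem. Let $E$ be a real field such that $\<x\>^{2/3}E$ and $\partial_xE$ are continuous and bounded. We do not yet assume that $\partial_xE=\rho$. Let $F=\mu+f$ solve the transport equation in \eqref{VP} with $f(1)=f_0$, and put
\begin{equation*}
f^\sharp(t,x,v)=-\mu'(v)\int_1^tE(s,x-(t-s)v)\,ds,\qquad h=f-f^\sharp.
\end{equation*}
Then $\partial_th+v\partial_xh=-E\partial_vf$ and $h(1)=f_0$. For $t\le T$, characteristics stay at a bounded distance from straight lines, so that $|f|+|f^\sharp|\lesssim_{T,E}\<v\>^{-11/3}$. Consequently, if $\psi'$ is bounded,
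\begin{equation}\label{Mom}
\partial_t\int\psi h\,dv+\partial_x\int v\psi h\,dv=E\int\psi'f\,dv.
\end{equation}
Taking $\psi=1$ and $\psi=v$, and using $\int\mu(v)e^{-iv\xi}dv=e^{-|\xi|}$, we find that on positive frequencies
\begin{equation}\label{DD}
D^2\int h\,dv=\partial_x^2\int(v+i)^2h\,dv-\partial_x\Big(E\int f\,dv\Big),\qquad D^2\int f^\sharp dv=-\partial_xE.
\end{equation}
For a solution of \eqref{VP}, the positive frequency part $E_+$ of $E$ should therefore satisfy
\begin{equation}\label{Field}
(D^2+1)E_+=\partial_x\cC\cP,\qquad\cP=\int(v+i)^2h\,dv-\frac12E^2.
\end{equation}

Our unknown will be the source $\cP$. Let $\cY$ be the Banach space of continuous functions on $\{t>1,\ x\in\Omega_t\}$, holomorphic in $x$, with norm
\begin{equation*}
\|\cP\|_\cY=\sup t^{1/3}r^{2/3}|\cP|.
\end{equation*}
Given $\cP\in\cY$, we set $G=\partial_x\cC\cP$, $a_0=\cC E_0$, $a_1=-\cC(j_0+i\rho_0)$, and
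\begin{equation}\label{Sol}
\begin{split}
E_+(t,x)&=\big[\cos(t-1)a_0+\sin(t-1)a_1\big](x+i(t-1))\\
&\quad+\int_1^t\sin(t-s)G(s,x+i(t-s))\,ds,\\
A_+(t,x)&=\big[\sin(t-1)a_0+(1-\cos(t-1))a_1\big](x+i(t-1))\\
&\quad+\int_1^t(1-\cos(t-s))G(s,x+i(t-s))\,ds.
\end{split}
\end{equation}
Thus $E_+$ solves the first equation in \eqref{Field}, $DA_+=E_+$ and $A_+(1)=0$. The first term of $E_+$ is the positive frequency part of $E^{osc}$.

Let $\cX$ be the complex Banach space of pairs $(A_+,A_-)$ of $C^1$ functions on $\{t\ge1,\ x\in\Omega_t\}$, holomorphic in $x$ and vanishing at $t=1$, with norm
\begin{equation*}
\|A\|_\cX=\sum_\pm\sup t^{1/3-\delta}r^{2/3}(|A_\pm|+|E_\pm|),\qquad E_\pm:=(\partial_t\mp i\partial_x)A_\pm.
\end{equation*}
In formulas, $A=A_++A_-$ and $E=E_++E_-$. We call a pair \emph{real} if $A_-(t,x)=\overline{A_+(t,\bar x)}$. In that case, by Cauchy's inequality, the restriction of $E$ to $\R$ is a field of the type considered above, and belongs to $H^1$. We denote by $A[\cP]$ the real pair defined by \eqref{Sol}. The linear estimate \eqref{Lin} of the appendix gives
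\begin{equation}\label{LinX}
\|A[\cP]\|_\cX\lesssim\eps+\|\cP\|_\cY,\qquad\|A[\cP]-A[\cP']\|_\cX\lesssim\|\cP-\cP'\|_\cY.
\end{equation}
The nonlinear estimates are contained in the next statement.

\begin{prop}\label{MainProp}
There is $\alpha_0>0$ such that the following holds when $\eps\le1$. To each holomorphic $\psi$ on $\Sigma$ with $|\psi(v)|\lesssim\<v\>^{2+1/50}$ corresponds a map $\cM_\psi$ from the ball $\{\|A\|_\cX\le\alpha_0\}$ to $\cY$, with
\begin{equation*}
\begin{split}
\|\cM_\psi[A]\|_\cY&\lesssim\eps+\|A\|_\cX^2,\\
\|\cM_\psi[A]-\cM_\psi[A']\|_\cY&\lesssim(\eps+\|A\|_\cX+\|A'\|_\cX)\|A-A'\|_\cX.
\end{split}
\end{equation*}
If $A$ is real and $x\in\R$, then $\cM_\psi[A]=\int\psi h\,dv$, and
\begin{equation}\label{Absf}
\int\<v\>|f(t,x,v)|\,dv\lesssim(\eps+\|A\|_\cX)t^{-1/2}.
\end{equation}
\end{prop}

Let us deduce existence, uniqueness and \eqref{Decay}. Since $\|EE'\|_\cY\le\|A\|_\cX\|A'\|_\cX$, the map
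\begin{equation*}
\cP\mapsto\cM_{(v+i)^2}[A[\cP]]-\tfrac12E^2
\end{equation*}
is a contraction of a ball $\{\|\cP\|_\cY\le C\eps\}$ for small $\eps$. Its fixed point satisfies \eqref{Field}.

We must check that $e=\int f\,dv-\partial_xE$ vanishes. By the proposition and the Fourier formula for $\int f^\sharp dv$, $e$ and the moments of $h$ in \eqref{DD} belong to $L^\infty_{loc}L^2$. By \eqref{DD} and \eqref{Field}, $D^2e=-\partial_x(Ee)$ on positive frequencies. The choice of $a_0,a_1$ gives $e=De=0$ there at $t=1$. Hence
\begin{equation*}
\widehat e(t,\xi)=-\int_1^ti\xi(t-s)e^{-(t-s)\xi}\,\widehat{Ee}(s,\xi)\,ds,\qquad\xi>0.
\end{equation*}
As $e$ is real, $\|e(t)\|_{L^2}\le\int_1^t\|E\|_{L^\infty}\|e\|_{L^2}ds$, so $e=0$ and $F$ solves \eqref{VP}. The bounds \eqref{Decay} follow from \eqref{Lin} and from Cauchy's inequality on discs of radius $\simeq t^{1-\delta}$.

Let $(\tilde F,\tilde E)$ be another solution in the class of the theorem, and let $t\le T$. The difference $\tilde F-F$ is transported by the measure preserving flow of $\tilde E$, with source $-(\tilde E-E)\partial_vF$, and $|\partial_vF|\lesssim_T\<v\>^{-3}$. Thus
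\begin{equation*}
\|\<v\>^2(\tilde F-F)(t)\|_{L^2_{x,v}}\lesssim_{T,\tilde E}\int_1^t\|\tilde E-E\|_{L^2}ds.
\end{equation*}
The continuity equation and the condition $\tilde E-E\in L^2$ give $\partial_t(\tilde E-E)=-\int v(\tilde F-F)dv$. Gronwall's inequality then shows that $\tilde F=F$.

\section{Proof of Proposition \ref{MainProp}}

Fix $t>1$ and $x\in\Omega_t$. We integrate over the line of complex velocities
\begin{equation*}
\Gamma_x:\quad w=w_1+i\,\frac{\Im x}{r(t,x)^2}(t+x_1w_1),\qquad w_1\in\R,
\end{equation*}
on which $|\Im w|\le\lambda\<w_1\>$. To $w\in\Gamma_x$ we attach the chord $\ell(s)=x-(t-s)w$, $1\le s\le t$, and the quantities
\begin{gather*}
r(s)=r(s,\ell(s)),\qquad R=\frac{r(t)}t,\qquad\omega=R+|w_1|,\qquad u=1+\frac{|x_1-tw_1|}{\omega},\\
\kappa=u^{-3/5}\omega^{-7/20}+t^{-1/2}R^{-1/3}\omega^{-1/50}.
\end{gather*}
The number $\kappa\le2\omega^{-1/50}$ will measure the effect of the field on the chord. Note that
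\begin{equation}\label{kap}
u\le2t,\qquad u^{-1/3+3\delta}(u+\omega)^{-2/3}\le\kappa,\qquad(u+\omega)^{-2/3}\le\omega\kappa.
\end{equation}

Let $\varphi(s)$ be the angle between the vectors $(s,\ell_1(s))$ and $(t,x_1)$. We have
\begin{equation*}
\Im\ell(s)=\frac{\Im x}{r(t)^2}\big(ts+x_1\ell_1(s)\big),\qquad\text{hence}\qquad|\Im\ell(s)|\le\lambda t^{-\delta}r(s)|\cos\varphi|.
\end{equation*}
Moreover $1-(s/t)^\delta|\cos\varphi|\ge\max(\delta\frac{t-s}t,\frac12\sin^2\varphi)$. It follows that $\Omega_s$ contains the closed disc of center $\ell(s)$ and radius $2m(s)$, where
\begin{equation}\label{Margin}
m(s)=\frac{\delta\lambda}5s^{-\delta}\,r(s)\Big(\frac{t-s}t+\sin^2\varphi(s)\Big),\qquad|\sin\varphi(s)|=\frac{(t-s)|x_1-tw_1|}{r(s)r(t)}.
\end{equation}
On this disc, $|A_\pm|+|E_\pm|\lesssim\|A\|_\cX\,\fa(s)$ with $\fa(s)=s^{-1/3+\delta}r(s)^{-2/3}$.

\medskip

We now perform the normal form transformation. It is useful only where $m\gtrsim\omega$, so we introduce
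\begin{equation*}
\chi=\frac m{m+\omega},\qquad q=(1-\chi)\fa=\frac{\chi\omega}m\fa.
\end{equation*}
The function $r\sin^2\varphi$ is Lipschitz in $(s,\ell_1)$, and $r(s)\lesssim t\omega$. Hence $|\dot m|\lesssim m+\omega$ and $|\dot\chi|\lesssim1-\chi$. For any $C^1$ path $X$ in the domain,
\begin{equation}\label{NF}
\begin{split}
E(s,X)&=\frac d{ds}\big[\chi A(s,X)\big]+K(s,X,\dot X),\\
K(s,y,p)&=(1-\chi)E-\dot\chi A-\chi\big[(p+i)\partial_xA_++(p-i)\partial_xA_-\big].
\end{split}
\end{equation}
For $|y-\ell(s)|\le m(s)$ and $|p-w|\le\omega$, Cauchy's inequality gives
\begin{equation}\label{BdK}
|K|+m|\partial_yK|+\omega|\partial_pK|+\omega\chi|\partial_xA|\lesssim\|A\|_\cX\,q.
\end{equation}
By Lemma \ref{Chord} of the appendix and the bound $\chi\le\min(1,r/\omega)$,
\begin{equation}\label{Bdq}
\int_1^ts^\delta q\,ds\lesssim\kappa,\qquad r(s)\gtrsim s+u,\qquad\chi\fa\lesssim s^{-1/3+\delta}(u+\omega)^{-2/3}.
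\end{equation}

\begin{lem}\label{TwoPoint}
There is $c_1>0$ such that, for $A\in\cX$ with norm $\alpha$ and $\zeta\in\mathbb{C}$ with $|\zeta|\alpha\kappa\le c_1$, the problems
\begin{equation*}
\begin{aligned}
\ddot X&=\zeta E(s,X),&X(1)&=\ell(1),&X(t)&=x,\\
\ddot Z&=\zeta\partial_xE(s,X)Z,\qquad&Z(1)&=1-t,\qquad&Z(t)&=0
\end{aligned}
\end{equation*}
have solutions which are holomorphic in $\zeta$ and satisfy
\begin{equation*}
|\dot X(1)-w|+|\dot X(t)-w|+|\dot Z(t)-1|\le C|\zeta|\alpha\kappa\le\lambda/2.
\end{equation*}
\end{lem}

\begin{proof}
For the estimates, we absorb $\zeta$ into $A$. If $\ddot U=\dot B+k$ and $U(1)=U(t)=0$, then
\begin{equation}\label{Green}
\begin{split}
U(s)&=\frac{t-s}{t-1}\int_1^s\big[B-(\sigma-1)k\big]d\sigma-\frac{s-1}{t-1}\int_s^t\big[B+(t-\sigma)k\big]d\sigma,\\
\dot U(s)&=B(s)-\frac1{t-1}\int_1^tB\,d\sigma+\int_1^s\frac{\sigma-1}{t-1}k\,d\sigma-\int_s^t\frac{t-\sigma}{t-1}k\,d\sigma.
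\end{split}
\end{equation}
We use repeatedly that $\frac{s-1}{t-1}\le\frac st$.

Consider $C^1$ paths $Y$ vanishing at $1$ and $t$, with norm $\|Y\|=\sup(|Y|/m+|\dot Y|/\omega)$. For $\|Y\|\le1$, let $U$ vanish at $1$ and $t$ and solve $\ddot U=E(s,\ell+Y)$. By \eqref{NF} and \eqref{BdK}, the formulas \eqref{Green} apply with $|B|\lesssim\alpha\chi\fa$ and $|k|\lesssim\alpha q$. Hence
\begin{equation*}
\begin{split}
|U(s)|&\lesssim\alpha\frac{t-s}t\Big[s^{2/3+\delta}(u+\omega)^{-2/3}+\int_1^t\min(s,\sigma)q\,d\sigma\Big],\\
|\dot U(s)|&\lesssim\alpha\Big[(u+\omega)^{-2/3}+\int_1^tq\,d\sigma\Big].
\end{split}
\end{equation*}
We have $m(s)\gtrsim s^{-\delta}(s+u)\frac{t-s}t$ and $s^{\delta-1}\min(s,\sigma)\le\sigma^\delta$. So \eqref{kap} and \eqref{Bdq} give $\|U\|\lesssim\alpha\kappa$. The map $Y\mapsto U$ is holomorphic. By Cauchy's inequality it is a contraction of $\{\|Y\|\le1/2\}$ when $c_1$ is small. Its fixed point defines $X=\ell+Y$ and is holomorphic in $\zeta$. Since $A(1)=0$ and $\chi(t)=0$, $B$ vanishes at both endpoints. Therefore
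\begin{equation*}
|\dot Y(1)|+|\dot Y(t)|\lesssim\alpha t^{-1/3+\delta}(u+\omega)^{-2/3}+\alpha\int_1^tq\,d\sigma\lesssim\alpha\kappa.
\end{equation*}

For the second problem, take a $C^1$ function $Z$ with $|Z|\le t-s$ and $|\dot Z|\le t\omega/s$. Let $U$ vanish at $1$ and $t$ and solve $\ddot U=\partial_xE(s,X)Z$. Linearizing \eqref{NF}, we may use \eqref{Green} with
\begin{equation*}
B=\chi\,\partial_xA\,Z,\qquad k=\partial_yK\,Z+\partial_pK\,\dot Z.
\end{equation*}
Since $(t-s)/m\lesssim ts^{\delta-1}$, we have
\begin{equation*}
|B|\lesssim\alpha\min\big(q(t-s),\ \chi\fa\,ts^{\delta-1}\big),\qquad|k|\lesssim\alpha q\,ts^{\delta-1}.
\end{equation*}
It follows from \eqref{Green}, \eqref{Bdq} and \eqref{kap} that
\begin{equation*}
|U|\lesssim\alpha\kappa(t-s),\qquad|\dot U|\lesssim|B|+\alpha\kappa\frac ts\lesssim\alpha\kappa\frac{t\omega}s,\qquad|\dot U(t)|\lesssim\alpha\kappa.
\end{equation*}
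The Neumann series starting from $Z=s-t$ therefore converges and has the required properties.
\end{proof}

We can now estimate the moments.

\begin{proof}[Proof of Proposition \ref{MainProp}]
Let $\alpha=\|A\|_\cX\le\alpha_0$. With $X,Z$ from the lemma, write $v_0=\dot X(1)$ and $v=\dot X(t)$. The disc of center $w$ and radius $\lambda/2$ lies in $\Sigma$ and contains both. Expand in powers of $\zeta$:
\begin{equation*}
\psi(v)f_0(\ell(1),v_0)\dot Z(t)=\sum_{n\ge0}\zeta^n\Phi^I_n,\qquad\psi(v)\big[\mu(v_0)-\mu(v)\big]\dot Z(t)=\sum_{n\ge1}\zeta^n\Phi^{II}_n.
\end{equation*}
For $|\zeta|\alpha\kappa\le c_1$, the second function is $O(\<w\>^{-49/50})$, because $|\mu'(v)|\lesssim\<v\>^{-3}$ on $\Sigma$. The first is $O(\eps\<w\>^{-49/50}\kappa^2)$, by \eqref{Data} and \eqref{Beam}. Set $\Psi_n=\Phi^I_n+\mathbf{1}_{n\ge2}\Phi^{II}_n$. Cauchy's inequality in $\zeta$ and $\kappa\le2$ give
\begin{equation}\label{Psi}
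|\Psi_n|\lesssim(\eps+\mathbf{1}_{n\ge2})(C\alpha)^n\<w\>^{-49/50}\kappa^2.
\end{equation}
We define
\begin{equation*}
\cM_\psi[A](t,x)=\sum_{n\ge0}\int_{\Gamma_x}\Psi_n\,dw.
\end{equation*}
By \eqref{Avg}, the $n$-th term is bounded by a constant times $(\eps+\mathbf{1}_{n\ge2})(C\alpha)^nt^{-1}R^{-2/3}$, and $t^{-1}R^{-2/3}=t^{-1/3}r(t,x)^{-2/3}$. This gives the first estimate when $\alpha_0$ is small.

The Taylor coefficients of $X$ in $\zeta$ are obtained recursively, by integrating products of derivatives of $E$ along $\ell$ against the Green function. They are thus defined and holomorphic on the open set of all $(x,w)$ whose chord satisfies $\ell(s)\in\Omega_s$ for $1\le s\le t$, and they are continuous in $t$. Differentiating the recursion in $w$ shows that the coefficients of $Z$ are the $w$-derivatives of those of $X$. Also, $\Psi_n$ is a homogeneous polynomial of degree $n$ in $A$. The Lipschitz estimate then follows from \eqref{Psi} and Cauchy's inequality in $\cX$.

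Continuity in $(t,x)$ follows by dominated convergence. For holomorphy, regard $w\in\Gamma_x$ as a smooth function of $(x,w_1)$. Since $\Psi_n$ is holomorphic in $(x,w)$,
\begin{equation*}
\partial_{\bar x}\int_{-N}^N\Psi_n\,\partial_{w_1}w\,dw_1=\Big[\Psi_n\,\partial_{\bar x}w\Big]_{w_1=-N}^{w_1=N}=O(N^{-1/50})
\end{equation*}
locally uniformly in $x$. Letting $N\to\infty$, we conclude that $\cM_\psi[A]\in\cY$.

Finally, let $A$ and $x$ be real, and take $\zeta=1$. Then $\Gamma_x=\R$, all the coefficients of $X$ are real, and their series converge uniformly in $w$ at the level of $v$ and $\dot Z(t)$. So $X$ is a characteristic, and $w\mapsto v$ is a diffeomorphism of $\R$ with derivative $\dot Z(t)$. Moreover,
\begin{equation*}
f(t,x,v)=f_0(\ell(1),v_0)+\mu(v_0)-\mu(v),\qquad\Phi^{II}_1=\psi(w)f^\sharp(t,x,w).
\end{equation*}
The second identity holds because $v-v_0=\zeta\int_1^tE(s,X)ds$ for every $\zeta$. Changing variables in $\int\psi f\,dv$, we get $\cM_\psi[A]=\int\psi(f-f^\sharp)dv$. The first identity and \eqref{Beam} give $|f|\lesssim(\eps+\alpha)\kappa\<w\>^{-3}$. This implies \eqref{Absf}, by the Cauchy-Schwarz inequality and \eqref{Avg}.
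\end{proof}

Two corollaries complete the proof of Theorem \ref{MainThm}. From now on $F$ is the solution constructed above and $x$ is real.

\begin{cor}
The estimate \eqref{Asym} holds.
\end{cor}

\begin{proof}
We may assume that $t$ is large. With $\tau=t-s$, we must bound $\int_1^t\sin\tau\,G(s,x+i\tau)ds$. If $\tau\le t^{9/10}$, the point $x+i\tau$ is at distance $\gtrsim t^{1-\delta}$ from the boundary of $\Omega_s^+$. Then $|G|\lesssim\eps t^{-2+\delta}$, and this range contributes $O(\eps t^{-11/10+\delta})$.

For $\tau\ge t^{9/10}$, we write $G=\frac1{2\pi i}\int_\R\cP(s,y)(y-x-i\tau)^{-2}dy$. Let $N=t^{1/2}$ and $\psi_1=(v+i)^2/(1+v^2/N^2)$. On $\Sigma$,
\begin{equation*}
|\psi_1|+N^{-1}|v\psi_1|\lesssim\<v\>^2,\qquad|(v+i)^2-\psi_1|\lesssim N^{-1/50}\<v\>^{2+1/50}.
\end{equation*}
Let $M=\int\psi_1h\,dv$. By Proposition \ref{MainProp} and the bound on $E^2$,
\begin{equation*}
|\cP-M|\lesssim\eps(N^{-1/50}+s^{-1/2})s^{-1/3}r^{-2/3}.
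\end{equation*}
By \eqref{Poisson}, this part contributes $O(\eps t^{-1-1/100}\log t)$. Next, $|\psi_1'|\lesssim\<v\>$ on $\R$. So \eqref{Mom} and \eqref{Absf} give $\partial_sM=\partial_yM_1+M_2$, with
\begin{equation*}
|M|+N^{-1}|M_1|\lesssim\eps s^{-1/3}r^{-2/3},\qquad|M_2|\lesssim\eps s^{-5/6+\delta}r^{-2/3}.
\end{equation*}
We integrate by parts in $s$, using $\sin\tau=\partial_s\cos\tau$, and move $\partial_y$ onto the kernel. By \eqref{Poisson}, the boundary terms are $O(\eps t^{-5/3})$, and the other terms are bounded by a constant times
\begin{equation*}
\eps t^{-2/3}\int_1^{t-t^{9/10}}\big(Ns^{-1/3}\tau^{-2}+s^{-5/6+\delta}\tau^{-1}\big)ds\lesssim\eps t^{-7/5}.\qedhere
\end{equation*}
\end{proof}

\begin{cor}\label{Scat}
The formula $\Xi(t,v)=-\int_1^t\int_s^\infty E(\sigma,\sigma v)\,d\sigma ds$, with an improper inner integral, defines a function such that $|\Xi|+t|\partial_t\Xi|\lesssim\eps\<v\>t^{2\delta}$. There is a continuous function $F_\infty$ such that, locally uniformly in $(z,v)\in\R^2$,
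\begin{equation*}
F\big(t,\ z+tv+\Xi(t,v),\ v+\partial_t\Xi(t,v)\big)=F_\infty(z,v)+O(t^{-1+5\delta}).
\end{equation*}
\end{cor}

\begin{proof}
On the real axis, $|\partial_x^jA_\pm|\lesssim\eps t^{-1+\delta-j(1-\delta)}$ for $j\le2$. We use \eqref{NF} with $\chi=1$, and denote the corresponding function $K$ by $K_1$. Then
\begin{equation*}
\partial_t\Xi=A(t,tv)-\int_t^\infty K_1(s,sv,v)\,ds,
\end{equation*}
which gives the bounds on $\Xi$.

The function $g(t,x,p)=F(t,x,p+A(t,x))$ is transported by the flow
\begin{equation}\label{Flow}
\dot X=P+A(t,X),\qquad\dot P=K_1(t,X,P+A(t,X)).
\end{equation}
Since $|\dot P|\lesssim t^{-2+2\delta}\<P\>$, the size of $\<P\>$ is preserved up to a constant. Along trajectories with bounded $P$,
\begin{equation*}
\Big|\frac d{dt}\partial_xg\Big|\lesssim t^{-2+2\delta}|\partial_xg|+t^{-3+3\delta}|\partial_pg|,\qquad\Big|\frac d{dt}\partial_pg+\partial_xg\Big|\lesssim t^{-2+2\delta}|\partial_pg|.
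\end{equation*}
Hence $n=\max(|\partial_xg|,|\partial_pg|/t)$ satisfies $\dot n\lesssim t^{-2+3\delta}n$ and stays bounded.

For bounded $(z,v)$, consider $\bar X=z+tv+\Xi$ and $\bar P=v+\partial_t\Xi-A(t,tv)$. We have $\bar X-tv=O(t^{2\delta})$. So $(\bar X,\bar P)$ solves the two equations in \eqref{Flow} up to errors $O(t^{-2+4\delta})$ and $O(t^{-3+5\delta})$ respectively. It follows that $\frac d{dt}g(t,\bar X,\bar P)=O(t^{-2+5\delta})$, and we let $F_\infty$ be the limit of $g(t,\bar X,\bar P)$. Finally, $F(t,\bar X,v+\partial_t\Xi)$ differs from $g(t,\bar X,\bar P)$ by $O(t|A(t,tv)-A(t,\bar X)|)=O(t^{-1+4\delta})$.
\end{proof}

\section{Appendix: analytical tools}

\subsection{Linear decay}

For $n=2,3$, $s\ge1$ and $\tau>0$, we have
\begin{equation}\label{Poisson}
\int_\R\frac{(s+|y|)^{-2/3}}{(|y-x_1|+\tau)^n}\,dy\lesssim\tau^{1-n}L^{-2/3},\qquad L=s+\tau+|x_1|.
\end{equation}
This is clear on the set where $s+|y|\ge L/4$. On its complement $|y-x_1|+\tau\ge3L/4$, and the contribution is $O(L^{1/3-n})$.

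\begin{lem}
The functions \eqref{Sol} satisfy, for $x\in\Omega_t$,
\begin{equation}\label{Lin}
|A_+|+|E_+|\lesssim(\eps+\|\cP\|_\cY)\log(2t)\,t^{-1/3}r(t,x)^{-2/3}.
\end{equation}
The integral terms alone obey this bound without $\eps$.
\end{lem}

\begin{proof}
Let $s<t$ and $\tau=t-s$. Since $r(t,x)\le r(s,x)+\tau$, the point $x+i\tau$ lies at height at least $(1-\lambda)\tau$ above the boundary of $\Omega_s^+$, which is a $\lambda$-Lipschitz graph. Lowering the contour towards this graph and using \eqref{Poisson}, we get
\begin{equation*}
|G(s,x+i\tau)|\lesssim\|\cP\|_\cY\,s^{-1/3}\tau^{-1}r(t,x)^{-2/3}.
\end{equation*}
Both $\sin\tau$ and $1-\cos\tau$ are $O(\min(1,\tau))$, and $\int_1^ts^{-1/3}\min(\tau^{-1},1)ds\lesssim t^{-1/3}\log(2t)$. This takes care of the integral terms.

By \eqref{Data}, $E_0$, $\rho_0$ and $j_0$ are $O(\eps\<x\>^{-1})$ on $\Sigma$; for $E_0$ this is where neutrality is used. Integrating on the curve $\Im y=-\frac32\lambda\<y_1\>$, we obtain $|a_0|+|a_1|\lesssim\eps\<x\>^{-1}\log(2\<x\>)$ on $\Omega_1^+$. For $x\in\Omega_t$, the point $x+i(t-1)$ lies in $\Omega_1^+$ and $\<x+i(t-1)\>\simeq r(t,x)$. We conclude since $r^{-1/3}\log(2r)\lesssim t^{-1/3}\log(2t)$.
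\end{proof}

\subsection{Integrals along chords}

We keep the notation of Section 4.

\begin{lem}\label{Chord}
We have $r(s)\gtrsim s+u$ for $1\le s\le t$, and
\begin{gather}
\int_1^ts^\delta q\,ds\lesssim\kappa,\label{Intq}\\
\int_\R\<w\>^{-49/50}\kappa^2\,dw_1\lesssim t^{-1}R^{-2/3},\label{Avg}\\
\<w\>^{-1}\<\ell(1)\>^{-2}\lesssim\kappa^2.\label{Beam}
\end{gather}
\end{lem}

\begin{proof}
Let $z=x_1-tw_1$, so that $\ell_1(s)=z+sw_1$. If $1\le s\le u/3$, then $s\omega\le|z|/2$, and so $r(s)\gtrsim\omega u$. If $s\ge u/3$, then $r(s)\ge s\gtrsim u$. This proves the first claim.

Let $s_*$ minimize $r$ on $[1,t]$. Then $2r(s)\ge\<w_1\>|s-s_*|$. If $\<w_1\>\le R/4$, we have in addition $r(s)\ge3Rt/4$. In all cases, $r(s)\gtrsim\omega|s-s_*|$. Consequently, if $r\gtrsim b$ on an interval $I$ and $0<\theta\le1$,
\begin{equation}\label{Basic}
\int_Ir^{-2/3}\frac{\omega\,ds}{\omega+\theta r}\lesssim\int_b^\infty\frac{y^{-2/3}dy}{\omega+\theta y}\lesssim\min\big(\theta^{-1}b^{-2/3},\ \theta^{-1/3}\omega^{-2/3}\big).
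\end{equation}

To prove \eqref{Intq}, we write $\tau=t-s$ and $\tilde m=r(\tau/t+\sin^2\varphi)$, so that
\begin{equation*}
s^\delta q\lesssim s^{-1/3+3\delta}\,r^{-2/3}\frac\omega{\omega+\tilde m}.
\end{equation*}
If $s\le t/2$, then $\tilde m\ge r/2$. The range $s\le u/3$ then contributes $O(u^{-1/3+3\delta}(\omega u)^{-2/3})$. The range $s\ge u/3$ contributes $O(u^{-1/3+3\delta}(u+\omega)^{-2/3})$, by \eqref{Basic}. Both are $O(\kappa)$.

Now let $s\ge t/2$, and set $\nu=\omega/R\ge1$. Since $-1/3+3\delta-0.18<-1/2$, it suffices to show that
\begin{equation}\label{Late}
\int_{\max(1,t/2)}^tr^{-2/3}\frac{\omega\,ds}{\omega+\tilde m}\lesssim t^{-0.18}R^{-0.38}\nu^{-0.02}.
\end{equation}
The curvature of the boundary enters through the inequality
\begin{equation}\label{Curv}
\frac{\tilde m}r\gtrsim\frac\tau t+\frac1{R^2}\min\Big(1,\frac{\tau\nu}t\Big)^2.
\end{equation}
This is obvious if $\nu\le3$. If $\nu\ge3$, then $|z|\ge t\omega/3$ and $r(s)\le Rt+\omega\tau$. So \eqref{Margin} gives $|\sin\varphi|\ge\frac{\tau\nu}{3R(t+\tau\nu)}$, and \eqref{Curv} follows.

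Where $\tau\le t/(2\nu)$, we have $r\simeq Rt$, and \eqref{Curv} gives $\tilde m/\omega\gtrsim\tau/\nu+\tau^2\nu/(R^2t)$. This part of the integral in \eqref{Late} is therefore at most a constant times
\begin{equation*}
(Rt)^{-2/3}\min\Big(\nu\log(2t),\ \frac t\nu,\ R\sqrt{\frac t\nu}\Big)\lesssim t^{-0.2}R^{-0.4}\nu^{-0.035}.
\end{equation*}
Here we took the geometric mean with weights $(0.42,\,0.33,\,0.25)$.

Where $\tau\ge t/(2\nu)$, we have $\tilde m\gtrsim r\max(\nu^{-1},R^{-2})$ and $r\ge t/2$. By \eqref{Basic}, this part is at most a constant times
\begin{equation*}
\min\big(\nu t^{-2/3},\ \nu^{-1/3}R^{-2/3},\ R^2t^{-2/3}\big)\le t^{-0.18}R^{-0.38}\nu^{-0.02},
\end{equation*}
now with weights $(0.22,\,0.73,\,0.05)$. This proves \eqref{Late}, and hence \eqref{Intq}.

In \eqref{Avg}, the second term of $\kappa$ contributes at most $t^{-1}R^{-2/3}\int\<w_1\>^{-51/50}dw_1$. For the first term, consider the set where $\<w_1\>\simeq\Lambda$, with $\Lambda\gtrsim R$ dyadic. There $\omega\simeq\Lambda$ and $\int u^{-6/5}dw_1\lesssim\Lambda/t$. This set contributes $O(t^{-1}\Lambda^{-0.68})$, and we sum over $\Lambda$. On the remaining set $\<w_1\>\le R/4$, we have $u\simeq t$ and $\omega\simeq R$, which gives $O(t^{-6/5}R^{-0.68})$.

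Finally, $u\lesssim r(1)\le\<\ell(1)\>$. Also $Rt\le r(1)+t\<w\>$, so that $\omega\lesssim\<w\>\<\ell(1)\>$. Hence $\kappa^2\gtrsim\<\ell(1)\>^{-1.9}\<w\>^{-0.7}$, which implies \eqref{Beam}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{BMM2} J. Bedrossian, N. Masmoudi and C. Mouhot, Linearized wave-damping structure of Vlasov-Poisson in $\R^3$, \emph{SIAM J. Math. Anal.} 54 (2022).

\bibitem{GMP} P. Germain, N. Masmoudi and B. Pausader, Non-neutral global solutions for the electron Euler-Poisson system in 3D, arXiv:1204.1536.

\bibitem{GS} R. Glassey and J. Schaeffer, Time decay for solutions to the linearized Vlasov equation, \emph{Transport Theory Statist. Phys.} 23 (1994).

\bibitem{HNR} D. Han-Kwan, T. Nguyen and F. Rousset, Asymptotic stability of equilibria for screened Vlasov-Poisson systems via pointwise dispersive estimates, \emph{Ann. PDE} 7 (2021).

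\bibitem{HNR2} D. Han-Kwan, T. Nguyen and F. Rousset, On the linearized Vlasov-Poisson system on the whole space around stable homogeneous equilibria, \emph{Comm. Math. Phys.} 387 (2021).

\bibitem{HNX} L. Huang, Q.-H. Nguyen and Y. Xu, Nonlinear Landau damping for the 2d Vlasov-Poisson system with massless electrons around Penrose-stable equilibria, arXiv:2206.11744.

\bibitem{HRV} H. J. Hwang, A. Rendall and J. J. L. Vel\'azquez, Optimal gradient estimates and asymptotic behaviour for the Vlasov-Poisson system with small initial data, \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{IN} A. D. Ionescu and Q.-H. Nguyen, Nonlinear Landau damping for the unconfined Vlasov-Poisson system in 2D, arXiv:2609.28251.

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping for the Vlasov-Poisson system in $\R^3$: the Poisson equilibrium, \emph{Ann. PDE} 10 (2024).

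\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011).

\bibitem{NWZ} Q.-H. Nguyen, D. Wei and Z. Zhang, A new proof of nonlinear Landau damping for the 3D Vlasov-Poisson system near Poisson equilibrium, arXiv:2411.18408.

\bibitem{Sha} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{Wei} D. Wei, Nonlinear stability of the one-dimensional screened Vlasov-Poisson equation, preprint (2024).

\end{thebibliography}

\end{document}
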